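# Categorical local Langlands for $\mathrm{GL}_n$ when $p>n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $F$ be a non-archimedean local field, of any characteristic, with residue characteristic $p>n$. We construct an equivalence between $\ell$-adic sheaves on the stack of rank $n$ isocrystals and ind-coherent sheaves on the stack of $n$-dimensional Langlands parameters. It sends the Whittaker sheaf to the structure sheaf, as conjectured by Zhu. There is no restriction on ramification. The main step identifies every block of the sheaf category, on all Newton strata at once, with the unipotent block of another group.

## 1. Introduction

Let $F$ have residue field $\mathbb F_q$, and put $k=\overline{\mathbb F}_q$. Let $L$ be the completed maximal unramified extension of $F$, with Frobenius $\sigma$. Coefficients are $\Lambda=\overline{\mathbb Q}_\ell\cong\mathbb C$, with $\ell\ne p$.

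For a quasi-split group $G$, let $\mathrm{Isoc}_G=LG/\mathrm{Ad}_\sigma LG$. Its Newton strata are $i_b:BG_b(F)\to\mathrm{Isoc}_G$, for $b\in B(G)$. Let $\mathrm{Loc}_G$ be the stack of Langlands parameters, and $\mathcal W$ the Gelfand–Graev representation. Zhu [Z1, Conjecture 4.6.4] predicts a natural equivalence
$$\mathrm{Shv}(\mathrm{Isoc}_G)\simeq\mathrm{IndCoh}(\mathrm{Loc}_G),\qquad i_{1*}\mathcal W\mapsto\mathcal O .$$
Fargues and Scholze [FS] make a parallel conjecture for $\mathrm{Bun}_G$. The two sheaf categories are compared in [GHILZ].

### Previous results

- Tori were treated by Zou [Zo] and Fu [Fu]. Fu also obtains the equivalence as the Frobenius trace of a monoidal functor.
- Zhu [Z2] proved the tame part of the conjecture for unramified groups.
- On the stratum $b=1$, a fully faithful functor is known for $\mathrm{GL}_n$ [BCHN], and for many blocks of other groups [HSX].
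- Dat and Fintzen [DF] reduce representations of $G(F)$ to depth zero. They note that the conjecture predicts such a reduction for the whole sheaf category.
- Hansen and Mann [HM] prove the Fargues–Scholze conjecture for $\mathrm{GL}_n$ over $p$-adic fields, conditionally on a compatibility with Eisenstein series. They report that this compatibility is work in progress, and has been announced for $\mathrm{GL}_2$ by Hamann and Imai.

### New results

The components $\mathrm{Loc}_\tau$ of $\mathrm{Loc}_{\mathrm{GL}_n}$ are indexed by the inertial types $\tau=r|_{I_F}$ of Weil–Deligne representations $(r,N)$.

**Theorem A.** *Let $G=\mathrm{GL}_n$ and $p>n$. There is an equivalence of $\Lambda$-linear stable $\infty$-categories*
$$\mathbb L:\mathrm{Shv}(\mathrm{Isoc}_G)\xrightarrow{\ \sim\ }\mathrm{IndCoh}(\mathrm{Loc}_G)$$
*with $\mathbb L(i_{1*}\mathcal W)\cong\mathcal O$. If $\pi$ is irreducible and its classical Langlands parameter has inertial type $\tau$, then $\mathbb L(i_{1*}\pi)$ is supported on $\mathrm{Loc}_\tau$.*

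Choose representatives $\tau_j$ for the Frobenius orbits of irreducible constituents of $\tau$. Let $f_j$ be the length of the orbit and $m_j$ the multiplicity. Let $F_j/F$ be unramified of degree $f_j$, and put
$$H=H_\tau=\prod_j\mathrm{Res}_{F_j/F}\mathrm{GL}_{m_j}.$$

**Theorem B.** *Let $G=\mathrm{GL}_n$ and $p>n$. There is a decomposition $\mathrm{Shv}(\mathrm{Isoc}_G)=\prod_\tau\mathcal C_\tau$, and there are equivalences $\Phi_\tau:\mathrm{Shv}^{\rm unip}(\mathrm{Isoc}_{H_\tau})\to\mathcal C_\tau$, such that:*

(a) *For each $b\in B(H)$ there is $b'\in B(G)$ such that $\Phi_\tau$ sends $*$-extensions from the stratum $b$ to $*$-extensions from the stratum $b'$.*

(b) *On the trivial strata, $\Phi_\tau$ is a $t$-exact equivalence from the Iwahori block of $H(F)$ to the Bernstein block attached to $\tau$ by the classical correspondence.*

(c) *$\Phi_\tau$ sends $\operatorname{c-Ind}_{H(\mathcal O_F)}^{H(F)}\mathrm{St}$ to the component of $\mathcal W$ in that block.*

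To my knowledge, Theorem A is the first unconditional equivalence of the full categories in arbitrary semisimple rank. The construction involves choices, and the compatibilities I prove are those listed. I do not prove compatibility with the Fargues–Scholze spectral action, which the conditional theorem of [HM] includes.

### Method

We attach a monoidal Hecke category to each wild type (§§3–4). We identify its tilting objects with Soergel's category (§5). We show that its Frobenius trace embeds in $\mathrm{Shv}(\mathrm{Isoc}_G)$ and is described by an ordinary additive category depending only on $H$ (§6). These traces generate (§7). Section 8 proves (a)–(c).

The types are those of Howe, Roche [Ro] and Yu. Their organization by walls follows [AFMO]. The use of Soergel theory follows [BY, RW, DLYZ, YZ]. I also recall related work of Kamgarpour–Schedler and J. Xia on Hecke categories of deeper level, and of Boyarchenko–Drinfeld and Bezrukavnikov–Chan on cleanness. The trace argument adapts that of Ben-Zvi–Nadler and [Z2] to a non-proper map. The good behaviour of tilting sheaves under the trace was observed in the tame case by Eteve and by Zhu.

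## 2. Conventions

We assume $p>n\ge2$, since $n=1$ is a case of [Fu].

We use the sheaf theory of [Z2, §10]. Spaces are perfect. Pullback means $f^!$ and pushforward means $f_*$. These satisfy base change coherently, and $f_*$ is left adjoint to $f^!$ when $f$ is ind-proper. $\mathrm{Hom}$ between sheaves is derived, and $\langle d\rangle=[d](d/2)$.

Convolution on $LG$ is formed with these functors. It is computed on $U\backslash LG/U$ for a small $\sigma$-stable congruence subgroup $U$. Shrinking $U$ introduces a shift, which we normalize away. Let $\mathrm{Ch}$ be pull-push along
$$U\backslash LG/U\leftarrow LG/\mathrm{Ad}_\sigma U\to\mathrm{Isoc}_G.$$
Since $gg'$ is $\sigma$-conjugate to $g'\sigma(g)$, we have
$$\mathrm{Ch}(X*Y)\cong\mathrm{Ch}(Y*\sigma X),\qquad X*\mathcal N\cong\mathcal N*\sigma X, \tag{2.1}$$
where $\mathcal N$ is pulled back from $\mathrm{Isoc}_G$. These isomorphisms are natural, and multiplicative in $X$.

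A *character* of a connected pro-algebraic group is a multiplicative rank one local system of finite order. We write characters as if they were functions. We fix an additive character $\psi$ of $L$, trivial on the maximal ideal and equal to an Artin–Schreier sheaf on $k$.

Let $K$ be an extension of a torus $T$ by a pro-unipotent group, with a character $\lambda$. The *$(K,\lambda)$-monodromic* sheaves are those generated under colimits by constructible $(K,\lambda)$-equivariant ones. Their inclusion has right adjoint $e_{K,\lambda}*-$. Here $e_{K,\lambda}$ is a shift of $\lambda$ tensored with the cofree unipotent local system on $T$. Its endomorphism ring is the completion $\hat R$ of $R=\mathrm{Sym}(X_*(T)\otimes\Lambda(1))$ at the augmentation ideal $R_+$ [Z2, §4].

We use two results of [Z2].

**(Z1)** The functors $i_b^!$ are jointly conservative. The functors $i_{b*}$ are continuous and fully faithful on the derived categories $\mathrm{Rep}(G_b(F))$.

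**(Z2)** For $H$ as above, $\mathrm{Shv}^{\rm unip}(\mathrm{Isoc}_H)$ is generated by the image under $\mathrm{Ch}$ of the unipotent monodromic Iwahori–Hecke category. It is also generated by the $*$-extensions of the Iwahori blocks of the groups $H_b(F)$. It is equivalent to $\mathrm{IndCoh}(\mathrm{Loc}_H^{\rm unip})$. This equivalence sends $\operatorname{c-Ind}_{H(\mathcal O_F)}^{H(F)}\mathrm{St}$, the unipotent part of the Iwahori–Whittaker representation, to $\mathcal O$.

*Theorem B implies Theorem A.* Extend $\tau_j$ to a representation $\tilde\tau_j$ of $W_{F_j}$. The map $(r_j)\mapsto\bigoplus_j\mathrm{Ind}(\tilde\tau_j\otimes r_j)$ on Weil–Deligne representations is an isomorphism $\mathrm{Loc}^{\rm unip}_H\cong\mathrm{Loc}_\tau$. Its inverse is given by the multiplicity spaces $\mathrm{Hom}_{I_F}(\tau_j,-)$. Compose $\Phi_\tau^{-1}$ with (Z2) and this isomorphism, and take the product over $\tau$. ∎

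## 3. Geometric types

Let $L'/L$ be the extension of degree $n!$. It is tame and cyclic, with group $\Gamma$, and contains every extension of degree at most $n$. Normalize the valuation by $v(L^\times)=\mathbb Z$. Choose a uniformizer $\varpi'$ with $\varpi'^{\,n!}\in L$.

A *pair* $(E,\xi)$ is a subextension $E$ of $L'/L$ with a character $\xi$ of $\mathcal O_E^\times$, such that no nontrivial $L$-automorphism of $E$ fixes $\xi|_{1+\mathfrak p_E}$. A *datum* $\mathfrak t$ is a family of pairs $(E_i,\xi_i)_{i\in I}$ with an identification $\bigoplus E_i=L^n$.

A *monomial* from $\mathfrak t'$ to $\mathfrak t$ is an element of $G(L)$ mapping each $E'_j$ onto some $E_i$ by a field isomorphism followed by a multiplication. It is *admissible* if these field isomorphisms match the characters. Two data are *equivalent* if there is an admissible monomial between them.

Let $\Xi$ be the set of the $n$ embeddings $a:E_i\to L'$. Then $\mathfrak g=\mathrm{End}_L(L^n)$ consists of the $\Gamma$-invariant $\Xi\times\Xi$ matrices over $L'$. The entry $A_{ab}$ ranges over the compositum $E_{ab}$ of the images of $a$ and $b$.

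On $1+\mathfrak p_{L'}$, let $\theta_a$ be the unique $n!$-th root of $\xi_i\circ a^{-1}\circ N_{L'/aE_i}$. Let $r_{ab}$ be the depth of $\theta_a/\theta_b$, with $r_{ab}=0$ if $\theta_a=\theta_b$. Then $r$ satisfies the ultrametric inequality. Also $r_{ab}\in v(E_{ab}^\times)$, because $\theta_a/\theta_b$ is fixed by $\mathrm{Gal}(L'/E_{ab})$.

Put $\epsilon_0=1/(10\cdot n!)$. A *point* is $u=(x,\epsilon)$, where $x\in\mathbb R^I$ and $(\epsilon_{ab})$ is antisymmetric, is $\Gamma$-invariant, depends only on $(\theta_a,\theta_b)$, and satisfies $|\epsilon_{ab}|<\epsilon_0$. Write $x_a=x_i$ for $a:E_i\to L'$. Put $f_{ab}=r_{ab}/2+\epsilon_{ab}$.

We have $f_{ab}\le f_{ac}+f_{cb}$, with strict inequality unless $r_{ac}=0$ or $r_{cb}=0$. So the conditions
$$v(A_{ab})+x_a-x_b\ge f_{ab} \tag{3.1}$$
define an order $\mathfrak k_u\subset\mathfrak g$. We define three connected subgroups of $LG$:

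- $K_u=\mathfrak k_u^\times$;
- its pro-unipotent radical $K_u^+$, consisting of the $1+A$ with (3.1) strict whenever $r_{ab}=0$;
- $Q_u$, consisting of the $1+A$ with (3.1) always strict.

Write $J_x=K_{(x,0)}$ and $Q_x=Q_{(x,0)}$. Replacing $f_{ab}$ by a constant $t$ defines the Moy–Prasad lattice $\mathfrak g_{\ge t}$ at $x$. Put $G_x=\mathfrak g_{\ge0}^\times$, and $G_{\ge t}=1+\mathfrak g_{\ge t}$ for $t>0$.

A *wall* is a nonempty locus of points where (3.1) is an equality, for given $a\ne b$ and a given value $v(A_{ab})\in v(E_{ab}^\times)$. It is *tame* if $r_{ab}=0$, and *wild* otherwise. Since $f_{ab}+f_{ba}=r_{ab}$, the pairs $(a,b)$ and $(b,a)$ define the same walls, with opposite inequalities.

**Lemma 3.1.** *Walls are proper hyperplanes, and no wall is both tame and wild.*

*Proof.* If $a\neq b$ and $\theta_a=\theta_b$, then $a,b$ lie over distinct $i,j$. The corresponding walls are $x_i-x_j\in v(E_i^\times)$.

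A wild wall whose equation involves $\epsilon$ is proper and not tame. The coordinate $\epsilon_{ab}$ vanishes identically only if some $\gamma\in\Gamma$ exchanges $\theta_a$ and $\theta_b$. Then $a$ and $b$ have the same image $E$, and $\gamma$ acts on $E$ as an involution inverting $\theta_a/\theta_b$. So $r_{ab}$ is an odd multiple of the valuation of a uniformizer of $E$. The equation $x_a-x_b\in r_{ab}/2+v(E^\times)$ is therefore incompatible with $x_a-x_b\in v(E^\times)$. ∎

**Lemma 3.2.** *There are rank one local systems $\Theta$ on the groups $K_u$, agreeing on intersections, such that:*

(i) *$\Theta$ is a character of $Q_u$ normalized by $K_u$. It is a character of $K_u$ if $u$ lies on no wild wall.*

(ii) *$K_u^+/Q_u$ is a sum of lines, one for each $\Gamma$-orbit of pairs $(a,b)$ having a wild wall through $u$. The pairing $\Theta([\cdot,\cdot])$ is perfect, and pairs the line $(a,b)$ with the line $(b,a)$.*

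*Proof.* For each closed ball $c\subset\Xi$ choose $a(c)\in c$. Put $\phi_c=\theta_{a(c)}/\theta_{a(c')}$, where $c'$ is the next larger ball, and put $\phi_\Xi=\theta_{a(\Xi)}$. Then $\theta_a=\prod_{c\ni a}\phi_c$. The depth of $\phi_c$ is at most the distance $r_c$ from $c$ to its complement. Extend $\phi_c$ trivially on Teichmüller units, and set
$$\Theta(A)=\prod_c\phi_c(\det\nolimits_cA),$$
where $\det_c$ is the principal minor.

By the Cauchy–Binet formula, $\det_c(AB)-\det_cA\det_cB$ is a sum of monomials. Each monomial is a product along closed paths in $\Xi$. One of these paths leaves $c$ by an entry of $A$ and returns by an entry of $B$. A closed path through $a\in c$ and $b\notin c$ has valuation at least $f_{ab}+f_{ba}\ge r_c>0$. In particular $\det_c$ is a unit on $K_u$. The valuation exceeds $r_c$ if $A$ or $B$ satisfies its wild inequalities strictly. This proves (i).

For $1+A,1+B\in K_u^+$, only the paths $a\to b\to a$ with $r_{ab}=r_c$ can have valuation exactly $r_c$. So the commutator pairing is
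$$\prod_{a,b}(\theta_a/\theta_b)(1+A_{ab}B_{ba}).$$
The character $\theta_a/\theta_b$ has depth exactly $r_{ab}$, and $\Gamma$-orbits have size prime to $p$. This proves (ii). ∎

The same proof works over $L'$. Thus the character in (i) is the restriction of a character that is trivial on root subgroups and equals $\prod\theta_a$ on the diagonal. In particular it does not depend on the choices $a(c)$.

If $u$ lies on no wall, then $K_u=T\ltimes K_u^+$, where $T=\mathbb G_m^I$ consists of the Teichmüller scalars. Put $\chi=\prod\xi_i|_T$ and $\lambda=\Theta\chi$. The character $\lambda$ restricts to $\prod\xi_i$ on $\prod\mathcal O_{E_i}^\times$.

Call $u=(x,\epsilon)$ *good* if it lies on no wall, the differences $x_i-x_j$ for $i\ne j$ are irrational, and $Q_x\subset K_u\subset J_x$. The last condition holds for small $\epsilon$. For good $u$, the group $G_x$ is an Iwahori subgroup.

## 4. Intertwining and cleanness

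Both propositions below are proved by induction on $n$, allowing any field between $L$ and $L'$ as base field. We first set up the induction.

Let $r\in v(L'^\times)$ be positive and at least as large as all the $r_{ab}$. Averaging one $\theta_a$ over $\Gamma$ gives an invariant character $\theta_0$ such that every $\theta_a/\theta_0$ has depth at most $r$. Write
$$(\theta_a/\theta_0)(1+y)=\psi(\beta_ay\bmod\mathfrak p_{L'})\qquad(v(y)\ge r),$$
with $\beta_a$ a Teichmüller multiple of the power of $\varpi'$ of valuation $-r$.

Then $\beta=\mathrm{diag}(\beta_a)$ lies in $\prod E_i$. The difference $\beta_a-\beta_b$ has valuation $-r$ if $r_{ab}=r$, and is zero otherwise. Let $M$ be the centralizer of $\beta$, and write $\mathfrak g=\mathfrak m\oplus\mathfrak m^\perp$. The group $M$ is a product of general linear groups over the factors of $L[\beta]$. On each factor, $K_u\cap M$ and $\Theta$ are the group and character attached to the corresponding subfamily of pairs.

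**Proposition 4.1.** *Let $u,u'$ be points for $\mathfrak t,\mathfrak t'$ lying on no wall. If $\Theta$ and ${}^g\Theta'$ agree on $K_u^+\cap gK'^+_{u'}g^{-1}$, then $g\in K_u\dot wK'_{u'}$ for a monomial $\dot w$. If $\lambda$ and ${}^g\lambda'$ agree on $K_u\cap gK'_{u'}g^{-1}$, then $\dot w$ is admissible.*

*Proof.* The second claim follows from the first by restriction to $\prod\mathcal O_{E_i}^\times$.

Let $r$ be the diameter of the set of all $\theta_a$ and $\theta'_a$. If $r=0$, all the fields equal $L$ and both groups are Iwahori subgroups. The claim is then the Bruhat decomposition.

If $r>0$, form $\beta$ and $\beta'$ using the same $\theta_0$. Put $\mathfrak n=\mathfrak g_{\ge r-2\epsilon_0}+(\mathfrak m^\perp\cap\mathfrak k_u)$. Then $1+\mathfrak n$ is a subgroup of $K_u^+$. On it, the estimate for closed paths gives
$$\Theta(1+A)=\theta_0(\det(1+A))\,\psi(\operatorname{tr}\beta A).$$
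The annihilator of $\mathfrak n$ under $\psi\circ\operatorname{tr}$ is
$$\mathfrak n^*=\mathfrak m_{>2\epsilon_0-r}\oplus[\beta,\mathfrak m^\perp\cap\mathfrak k_u].$$
By hypothesis, $\beta-g\beta'g^{-1}$ annihilates $\mathfrak n\cap g\mathfrak n'g^{-1}$. So $\beta+\mathfrak n^*$ meets $g(\beta'+\mathfrak n'^*)g^{-1}$.

Take an element $\beta+Y+[\beta,A]$ of $\beta+\mathfrak n^*$, with $A\in\mathfrak g_{\ge s}$ and $s\ge r/2-\epsilon_0$. Conjugation by $1+A$ gives an element of the same form, with the new $A$ in $\mathfrak g_{\ge s+2\epsilon_0}$. Iterating removes $A$. After changing $g$ within its double coset, we therefore have
$$\beta+Y=g(\beta'+Y')g^{-1},\qquad Y\in\mathfrak m_{>-r},\quad Y'\in\mathfrak m'_{>-r}.$$

The eigenvalues of $Y$ have valuation greater than $-r$. So $\beta$ acts on each generalized eigenspace of $\beta+Y$ by the term of valuation $-r$ in the eigenvalue. The same holds for $\beta'$, and hence $\beta=g\beta'g^{-1}$.

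This element is not scalar, since $r$ is the diameter. Thus $g$ identifies the factors of $M'$ with those of $M$, and these have smaller rank. Apply induction to each factor. ∎

Let $\mathcal X$ carry commuting left and right actions of a group. For a subgroup $S$, write $\mathcal X/S$ for the quotient by conjugation. For $S\subset S'$, a sheaf $A$ on $\mathcal X/S$ is *clean up to $S'$* if $f_!A\to f_*A$ is an isomorphism, where $f:\mathcal X/S\to\mathcal X/S'$.

**Proposition 4.2.** *Let $u$ be good and $K=K_u$. A sheaf on $\mathcal X/K$ whose pullback to $\mathcal X$ is left $(K^+,\Theta)$-equivariant is clean up to $G_x$.*

*Proof.* We use the following criterion. Let $N\subset S$ be pro-unipotent and normal in $S'$. Suppose that the pullback of $A$ along the left action $N\times\mathcal X\to\mathcal X$ descends to a finite-dimensional commutative quotient of $N$, on which $S'$ acts. Let $N^\vee$ be the Serre dual of that quotient.

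Pulling back and taking the Fourier–Deligne transform in the first variable is conservative. It commutes with both $f_!$ and $f_*$. Suppose the transform is supported on $Z\times\mathcal X$, where $Z\subset N^\vee$ is closed and $S$-stable, and $S'\times^SZ\to N^\vee$ is proper. Then both pushforwards are taken along a proper map, so $A$ is clean up to $S'$.

Let $r=\max r_{ab}$. If $r=0$, then $K=G_x$. Otherwise consider
$$K\subset S_1=KG_{\ge r/2}\subset S_2=M_xG_{\ge r/2}\subset G_x.$$

*From $K$ to $S_1$.* Take $N=K\cap G_{\ge r/2}$ and $Z=\{\Theta|_N\}$. The image of $N$ is Lagrangian in the span of the lines of $J_x^+/Q_x$ with $r_{ab}=r$. By Lemma 3.2(ii), the stabilizer of $\Theta|_N$ in $S_1$ is therefore $K$. Its orbit is closed, being an orbit of the unipotent group $G_{\ge r/2}$. So the criterion applies.

*From $S_1$ to $S_2$.* By Lemma 3.2, $S_1$ normalizes $(K^+\cap M)G_{>r/2}$ together with $\Theta$. So the pushforward to $\mathcal X/S_1$ is still left $(K^+\cap M,\Theta)$-equivariant. The base change of $\mathcal X/S_1\to\mathcal X/S_2$ to the smooth cover $\mathcal X/M_x$ is $\mathcal X/(K\cap M)\to\mathcal X/M_x$. Apply induction to the factors of $M$.

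*From $S_2$ to $G_x$.* Take $N=G_{>r/2}$. Identify $B\in\mathfrak g_{\ge-r}/\mathfrak g_{\ge-r/2}$ with the character $\theta_0(\det(1+A))\psi(\operatorname{tr}BA)$. Let $Z$ be the image of $\beta+\mathfrak m_{>-r}$. It is $S_2$-stable and contains $\Theta|_N$, so it contains the Fourier support.

The map $\operatorname{ad}\beta$ is bijective on the associated graded of $\mathfrak m^\perp$. Successive approximation therefore identifies $G_x\times^{S_2}Z$ with the preimage of the orbit of $\bar\beta\in\mathfrak g_{\ge-r}/\mathfrak g_{>-r}$.

Use a basis consisting of powers of uniformizers of the $E_i$. Then $G_x$ acts on this graded piece through the diagonal torus, and $\bar\beta$ is the direct sum of an invertible monomial matrix and a zero matrix. Its orbit consists of the matrices of the same shape with the same products along cycles. This set is closed, so the criterion applies. ∎

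## 5. The Hecke category

For points on no wall, let $\mathcal M_{u,u'}$ be the category of sheaves on $LG$ that are left $(K_u,\lambda)$-monodromic and right $(K_{u'},\lambda)$-monodromic. Put
$$e_u=e_{K_u,\lambda},\qquad d(u,u')=\dim K_u/(K_u\cap K_{u'}),\qquad\nabla_{uu'}=e_u*e_{u'}\langle d(u,u')\rangle.$$
A tame wall between $i$ and $j$ is *relevant* if $(E_i,\xi_i)\cong(E_j,\xi_j)$. An *alcove* is a component of the complement of the relevant walls.

Suppose $z$ lies on no wild wall. For $u$ near $z$, the group $K_u$ is the preimage of a Borel subgroup of the reductive group $\bar G_z=K_z/K_z^+$. Pullback followed by tensoring with $\Theta$ embeds the monodromic Hecke categories of $\bar G_z$ into ours, compatibly with convolution.

**Lemma 5.1.** *Each $\nabla_{uu'}$ is invertible. If no relevant wall separates $u'$ from both $u$ and $u''$, then $\nabla_{uu'}*\nabla_{u'u''}\cong\nabla_{uu''}$.*

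*Proof.* First suppose that no wall at all separates $u'$ from both. Entry by entry, $\mathfrak k_{u'}=(\mathfrak k_{u'}\cap\mathfrak k_u)+(\mathfrak k_{u'}\cap\mathfrak k_{u''})$. Hence $K_{u'}=(K_{u'}\cap K_u)(K_{u'}\cap K_{u''})$, and $e_u*e_{u'}*e_{u''}=e_u*e_{u''}$. The dimensions $d$ add, so the formula holds.

Next let $u,u'$ be adjacent, and let $z$ be a generic point of the wall between them.

- If the wall is wild, $K_u^+$ and $K_{u'}^+$ give complementary Lagrangians in $K_z^+/Q_z$. Fourier inversion gives $\nabla_{uu'}*\nabla_{u'u}\cong e_u$.
- If the wall is tame, $\bar G_z$ is $\mathrm{GL}_2$ times a torus, and $\nabla_{uu'}$ is the usual intertwining kernel. It is invertible. If the wall is not relevant, $\chi$ is nontrivial on the coroot, so the kernel is clean and its inverse is $\nabla_{u'u}$ [Z2, §4; DLYZ].

Invertibility follows by using a minimal gallery. For the general formula, follow a minimal gallery from $u'$ to $u''$. Each step either falls under the first paragraph or cancels a crossing of a wall that is not relevant. ∎

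Fix a good point $u$, and write $K,e,\mathcal M$ for $K_u,e_u,\mathcal M_{u,u}$. Let $\tilde W$ be the group of admissible monomials from $\mathfrak t$ to itself, modulo $\prod\mathcal O_{E_i}^\times$. It is a product of groups $\mathbb Z^m\rtimes S_m$, one for each isomorphism class of pairs, where $m$ is the multiplicity.

The reflection hyperplanes of $\tilde W$ are the relevant walls. So $\tilde W=W\rtimes\Omega$, where $W$ is an affine Coxeter group and the free abelian group $\Omega$ stabilizes the alcove of $u$. Put
$$\nabla_w=\nabla_{u,wu}*\delta_{\dot w},\qquad\Delta_w=(\nabla_{w^{-1}})^{-1}.$$
By Lemma 5.1, both families are multiplicative when lengths add, and $\Delta_\omega=\nabla_\omega$ for $\omega\in\Omega$. For an object $A$, let $A/R_+$ denote its Koszul complex on the generators of $R$.

**Lemma 5.2.** (i) *$\mathrm{Hom}(\Delta_w,\nabla_{w'})$ is $\hat R$ if $w=w'$, and is zero otherwise.*

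(ii) *The objects $\nabla_w/R_+$ compactly generate $\mathcal M$. Their external products compactly generate the analogous category on $LG\times LG$.*

(iii) *A sheaf that is monodromic on the two sides for inequivalent data is zero. This also holds for one variable of $LG\times LG$.*

*Proof.* The sheaf $\nabla_w$ is a $*$-extension from $K\dot wK$. These double cosets are distinct, since they lie in distinct double cosets of the Iwahori subgroup $G_x$. With $d=d(u,wu)$, adjunction gives
$$\mathrm{Hom}(\Delta_w,\nabla_{w'})=\mathrm{Hom}(\delta_{\dot w}*e,\nabla_{w'})\langle d\rangle.$$
The $!$-restriction of $\nabla_{w'}$ to $\dot wK$ is zero for $w'\neq w$, and is $\delta_{\dot w}*e\langle-d\rangle$ for $w'=w$. This proves (i). The same adjunction shows that $\Delta_w$ is a $!$-extension from $K\dot wK$.

A constructible equivariant sheaf has zero stalk and costalk at $g$ unless $g$ intertwines the characters. By Proposition 4.1, such a sheaf is built from finitely many $*$-extensions from admissible double cosets. The stabilizers are unit groups of orders, so they are connected. Each of these cosets therefore carries exactly one irreducible equivariant local system, whose $*$-extension is a shift of $\nabla_w/R_+$. The same argument works on $LG\times LG$. This proves (ii) and (iii). ∎

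### Tilting objects

All these objects are defined over finite fields. We grade the Frobenius-finite morphisms by weight, so that $R$ is generated in degree $2$. Write $\{1\}$ for the grading shift. The isomorphisms above have degree zero. We use two results.

**(BY)** [BY, §§4–5 and Appendix C, in Verdier dual form]. The unipotent monodromic Hecke category of a reductive group contains objects $B_s$, with triangles
$$\Delta_s\to B_s\to e\{1\},\qquad e\{-1\}\xrightarrow{\eta_s}B_s\to\nabla_s .$$
We have $\Delta_s*B_s\cong B_s\{-1\}\cong B_s*\Delta_s$. The graded monoidal category generated by the $B_s$ is $R$-linearly equivalent to the category of Bott–Samelson bimodules. The second triangle is given by a generator of $\mathrm{Ext}^1(\nabla_s,e)\cong\hat R/\alpha_s$, where $\alpha_s\in R$ is the coroot. The pair $(B_s,\eta_s)$ is unique up to a unique isomorphism of degree zero.

**(EW)** [EW; see RW for the affine realization]. The diagrammatic category $\mathcal D$ of $(W,R)$ is generated by dots, trivalent vertices and braid vertices. Each defining relation lies in a finite standard parabolic subgroup. For such a subgroup, one obtains the Bott–Samelson bimodules.

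For a word $\underline x$, write $\prod_{s\in\underline x}(H_s+\mathsf v)=\sum_wp_w(\underline x)H_w$ in the Hecke algebra. Then $\mathrm{Hom}_{\mathcal D}(\underline x,\underline y)$ is $R$-free of graded rank $\sum_wp_w(\underline x)p_w(\underline y)$. Over $\mathrm{Frac}(R)$, the idempotent completion of $\mathcal D$ is semisimple, with invertible simple objects.

Let $W'\subset W$ be a finite standard parabolic subgroup, and let $z$ be a generic point of the corresponding face of the alcove. By Lemma 3.1, all walls through $z$ are relevant. So $\bar G_z$ has Weyl group $W'$, and $\lambda$ extends to $K_z$. Choose $u'$ near $z$ in the alcove of $u$. Twisting by $\lambda$ and conjugating by $\nabla_{uu'}$ embeds the unipotent Hecke category of $\bar G_z$ monoidally in $\mathcal M$. By Lemma 5.1, this embedding preserves $\Delta_w$ and $\nabla_w$.

In particular we obtain pairs $(B_s,\eta_s)$ in $\mathcal M$. Let $\mathcal T$ be the additive monoidal category generated by the $B_s$ and the $\nabla_\omega$. Its morphisms are the Frobenius-finite morphisms of all weights.

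**Proposition 5.3.** *For $A,B\in\mathcal T$, the complex $\mathrm{Hom}_{\mathcal M}(A,B)$ lies in degree zero and is the completion of $\mathrm{Hom}_{\mathcal T}(A,B)$. The subcategory generated by the $B_s$ is canonically equivalent to $\mathcal D$.*

*Proof.* If $ws>w$, then $\Delta_w*B_s$ is an extension of $\Delta_w\{1\}$ by $\Delta_{ws}$. If $ws<w$, it equals $\Delta_{ws}*B_s\{-1\}$. So a product $B_{\underline x}$ has a $\Delta$-filtration with multiplicities $p_w(\underline x)$. Likewise it has a $\nabla$-filtration, with $\mathsf v$ inverted. Lemma 5.2(i) now gives the first claim. It also shows that the morphism modules are free, of the same graded ranks as in $\mathcal D$.

For each finite $W'$, (BY) gives a monoidal functor $\mathcal D_{W'}\to\mathcal T$. We normalize it to send each generator with its unit dot to $(B_s,\eta_s)$. Every other generating morphism lies in a one-dimensional graded piece. Its image is therefore determined: the other dot by the barbell relation, the trivalent vertices by the unit relations, and the braid vertices by the Jones–Wenzl relation.

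So these functors agree on common generators. Since each relation lies in some $W'$, they define a monoidal functor $\mathcal D\to\mathcal T$.

Over $\mathrm{Frac}(R)$, this functor sends the simple objects to invertible objects, which are nonzero. It is therefore faithful. It is full because the graded dimensions agree. ∎

The functor $\mathcal T\to\mathcal M$ extends to $K^b(\mathcal T)$. The triangles in (BY) lift every $\Delta_w$ and $\nabla_w$ to $K^b(\mathcal T)$.

## 6. The trace of Frobenius

Call $\mathfrak t$ *stable* if it is equivalent to $\sigma\mathfrak t$. If $\sigma^f$ fixes the class of a pair $(E,\xi)$, it lifts to an automorphism of $E$ preserving $\xi$. This lift descends $E$ to a finite extension of $F$. So after conjugating a stable datum, we may assume that $\sigma$ permutes its pairs, and that the pairs in each orbit are pairwise non-isomorphic.

Let $j$ index the $\sigma$-orbits of isomorphism classes of pairs. Let $f_j$ be the length of the orbit and $m_j$ the multiplicity. Define $H=\prod_j\mathrm{Res}_{F_j/F}\mathrm{GL}_{m_j}$. Then $(\tilde W,T,\sigma)$ is the same for $\mathfrak t$ as for $H$.

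Sections 5 and 6 also apply to $H$, with $K$ an Iwahori subgroup and $\lambda=1$. In that case Proposition 4.1 is the Bruhat decomposition, and Proposition 4.2 is vacuous.

Choose $y_0\in\mathbb R^I$ whose coordinates depend only on $j$ and have irrational differences for distinct $j$. Take the good point $u$ near $(y_0,0)$, in a $\sigma$-stable alcove. Identify $\mathcal M$ with $\mathcal M_{u,\sigma u}$ by convolving with $\nabla_{u,\sigma u}$. In this way we view $\mathrm{Ch}$ as a functor on $\mathcal M$. Formula (2.1) becomes
$$\mathrm{Ch}(X*Y)\cong\mathrm{Ch}(Y*\varphi X),\qquad\varphi X=\nabla_{u,\sigma u}*\sigma X*\nabla_{\sigma u,u}.$$
We have $\varphi\nabla_w\cong\nabla_{\sigma w}$. On the generators of $R$, the map $\varphi$ acts as $q^{\pm1}$ times a permutation.

Define a category $\mathcal A$ with the objects of $\mathcal T$, and with morphisms
$$\mathrm{Hom}_{\mathcal A}(A,B)=\int^{X\in\mathcal T}\mathrm{Hom}_{\mathcal T}(X*A,B*\varphi X). \tag{6.1}$$
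Composition convolves the objects $X$. Each $X$ has a dual $X^\vee$, because it is built from invertible objects. A morphism $X*A\to B*\varphi X$ therefore gives
$$\mathrm{Ch}A\to\mathrm{Ch}(X^\vee*B*\varphi X)\cong\mathrm{Ch}(X*X^\vee*B)\to\mathrm{Ch}B.$$
This defines a functor from $\mathcal A$ to the homotopy category of $\mathrm{Shv}(\mathrm{Isoc}_G)$.

Let $\mathcal X$ have commuting left and right $LG$-actions. Let $c_{\mathcal X}$ be pushforward along $\mathcal X/U\to\mathcal X/LG$, restricted to sheaves that are $(K,\lambda)$-monodromic on both sides.

**Lemma 6.1.** *The functor $c_{\mathcal X}$ has a continuous right adjoint $c^R_{\mathcal X}$, which is a shift of $\mathcal N\mapsto e*\mathcal N*e$. The Beck–Chevalley maps for pullback and pushforward along equivariant maps are isomorphisms.*

*Proof.* Factor the map as $\mathcal X/U\to\mathcal X/K\to\mathcal X/G_x\to\mathcal X/LG$.

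Our sheaves have unipotent monodromy for the conjugation action of $K$. On such sheaves, the first pushforward is left adjoint to a shift of pullback. The counit is the projection of $H^*(K)=H^*(T)$ onto its top degree. On equivariant generators, the adjunction is Poincaré duality for this exterior algebra.

The resulting sheaf is left $(K^+,\Theta)$-equivariant. By Proposition 4.2, the second pushforward agrees on such sheaves with $f_!$. The third map is ind-proper. In both cases the unit of the adjunction is induced by the closed diagonal.

In each step, the right adjoint is thus pullback followed by averaging into the relevant subcategory. These functors commute with equivariant pullback and pushforward, by base change. So do the counit and the two units just described. This gives the Beck–Chevalley property for each step, and hence for the composite. ∎

**Theorem 6.2.** *For $A,B\in\mathcal T$, the object $\mathrm{Ch}A$ is compact, and*
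$$\mathrm{Hom}(\mathrm{Ch}A,\mathrm{Ch}B)=\mathrm{Hom}_{\mathcal A}(A,B),$$
*concentrated in degree zero. Objects coming from inequivalent data are orthogonal.*

*Proof. Step 1: base change.* Consider
$$\mathcal X_0=U\backslash LG\times LG/U\ \leftarrow\ \mathcal X_1=(LG\times LG)/U\ \to\ \mathcal X_2=(LG\times LG)/LG.$$
The last two quotients are for the action $(g,g')\mapsto(hg,g'\sigma(h)^{-1})$. On all three spaces, $LG$ acts on the right of $g$ and on the left of $g'$. Identify $\mathcal X_2$ with $LG$ by $(g,g')\mapsto g'\sigma(g)$.

Then $c_{\mathcal X_0}$ is convolution and $c_{\mathcal X_2}$ is $\mathrm{Ch}$. Pull-push from $\mathcal X_0$ to $\mathcal X_2$ is a functor $\mathrm{rot}$ with $\mathrm{rot}(X\boxtimes Y)=Y*\sigma X$. Pull-push from $\mathcal X_0/LG$ to $\mathcal X_2/LG$ is $\mathrm{Ch}$. So Lemma 6.1 gives
$$\mathrm{Ch}^R\,\mathrm{Ch}B\cong\mathrm{rot}(c^R_{\mathcal X_0}B). \tag{6.2}$$
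The sheaf $c^R_{\mathcal X_0}B$ is monodromic for all four translation actions. If $B$ comes from an inequivalent datum, it vanishes by Lemma 5.2(iii). This proves orthogonality.

*Step 2: the derived coend.* Write $\int^X_{\mathbf L}$ for the derived coend over $\mathcal T$. There is a natural map
$$\int_{\mathbf L}^XX\boxtimes(X^\vee*B)\to c^R_{\mathcal X_0}B.$$
Test it against the compact generators $A_1\boxtimes A_2$ of Lemma 5.2(ii). By the Künneth formula, it becomes
$$\int_{\mathbf L}^X\mathrm{Hom}(A_1,X)\otimes\mathrm{Hom}(X*A_2,B)\to\mathrm{Hom}(A_1*A_2,B).$$
Here $A_1$ comes from $K^b(\mathcal T)$. Completion does not affect morphisms out of $A_1$, because $A_1$ is a Koszul complex. So this map is an isomorphism by the Yoneda lemma.

With (6.2), it follows that
$$\int_{\mathbf L}^X\mathrm{Hom}_{K^b(\mathcal T)}(X*A,B*\varphi X)\to\mathrm{Hom}(\mathrm{Ch}A,\mathrm{Ch}B) \tag{6.3}$$
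is an isomorphism when $A$ is replaced by $A/R_+$.

*Step 3: concentration in degree zero.* Take $A,B\in\mathcal T$. The $\nabla$-filtrations give an exhaustive filtration of the bimodule $\mathrm{Hom}_{\mathcal T}(Y,X)$, with pieces $\mathrm{Hom}(Y,\nabla_w)\otimes_R\mathrm{Hom}(\Delta_w,X)$. So the left side of (6.3) is filtered by the Hochschild complexes
$$R\otimes^{\mathbf L}_{R\otimes R}\mathrm{Hom}_{K^b(\mathcal T)}(\Delta_w*A,\ B*\varphi\nabla_w).$$

The object $\Delta_w*A$ has a $\Delta$-filtration, and $B*\varphi\nabla_w$ has a $\nabla$-filtration. So this $\mathrm{Hom}$ lies in degree zero and is filtered by copies of $R$. On each copy, the two actions of $R$ differ by $q^{\pm1}\gamma$, for a permutation $\gamma$. The operator $1-q^{\pm1}\gamma$ is invertible on the generators of $R$. Hence the Hochschild complex of that copy is the Koszul resolution of $\Lambda$.

Therefore the left side of (6.3) lies in degree zero, and equals (6.1).

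*Step 4: removing the Koszul complex.* If $f\in R^{\tilde W}$, its left and right actions on objects of $\mathcal T$ agree. Taking $X=e$ in (6.1) shows that $f-\varphi f$ acts by zero on $A$ in $\mathcal A$. It therefore acts by zero on $\mathrm{Ch}A$. Since $1-\varphi$ is invertible on $R_+^{\tilde W}$, a power of $R_+$ kills the cohomology of both sides of (6.3).

So the cone of (6.3) has nilpotent $R_+$-action on its cohomology, and its Koszul complex is acyclic. It is therefore zero.

Finally, $\mathrm{Ch}(A/R_+)$ is compact by Lemma 6.1. If a nilpotent endomorphism of an object has compact cone, then the object is compact, being a summand of the cone of a power. Applying this to each generator of $R$ shows that $\mathrm{Ch}A$ is compact. ∎

Let $\mathcal C_{\mathfrak t}$ be the subcategory generated by $\mathrm{Ch}(\mathcal T)$ under shifts and colimits. By Theorem 6.2, it is the derived category of $\mathcal A$-modules.

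**Proposition 6.3.** *The category $\mathcal A$ is the same for $\mathfrak t$ as for $H$. Hence there is an equivalence $\Phi:\mathrm{Shv}^{\rm unip}(\mathrm{Isoc}_H)\to\mathcal C_{\mathfrak t}$ with $\Phi(\mathrm{Ch}\nabla_w)\cong\mathrm{Ch}\nabla_w$.*

*Proof.* The functor $\varphi$ and conjugation by $\nabla_\omega$ permute the rigid pairs $(B_s,\eta_s)$. These pairs determine the images of all generators of $\mathcal D$. So the resulting actions on $\mathcal D$, and their compatibilities, depend only on $(\tilde W,\sigma,q)$.

Objects of $\mathcal T$ are sums of objects $D*\nabla_b$, with $D\in\mathcal D$ and $b\in\Omega$. The only further input to (6.1) is the family of lines of degree zero morphisms
$$\nabla_\omega*\nabla_b\to\nabla_{b'}*\varphi\nabla_\omega\qquad(\omega b=b'\sigma(\omega)),$$
with their composition law. They form a central extension, by $\Lambda^\times$, of the groupoid $\Omega/\mathrm{Ad}_\sigma\Omega$. It suffices to split this extension.

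If there is only one index $j$, every automorphism group in the groupoid is $\Omega^\sigma\cong\mathbb Z$. So the extension splits.

In general, let $M$ be the $F$-rational Levi subgroup with one block for each $j$. Let $N,\bar N$ be the unipotent radicals of opposite parabolic subgroups with Levi factor $M$. The extension for $M$ is a product of split extensions. We compare it with the extension for $G$.

We have $K=K_NK_MK_{\bar N}$, and $\lambda$ is trivial on the outer factors. These factors are $\sigma$-stable, by the choice of $y_0$. Let $\Omega^+$ consist of the $\omega$ with $\dot\omega K_N\dot\omega^{-1}\subset K_N$ and $\dot\omega^{-1}K_{\bar N}\dot\omega\subset K_{\bar N}$. This is a $\sigma$-stable monoid. It generates $\Omega$, because it contains the product of any $\omega$ with a sufficiently dominant central element of $M$.

Let $X,Y$ be monodromic sheaves on $LM$, supported on double cosets from $\Omega^+$. Then $e*X*e*Y*e\cong e*X*Y*e$: the middle $K_N$ is absorbed on the left, and the middle $K_{\bar N}$ on the right. Thus $X\mapsto e*X*e$ is monoidal on these sheaves and commutes with $\varphi$. It sends $\nabla^M_\omega$ to $\nabla_\omega$, up to a shift and twist that is additive in $\omega$.

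So the 2-groups formed by the $\nabla_\omega$ for $M$ and for $G$ agree over $\Omega^+$, together with $\varphi$. Such structures are classified by cohomology of $\Omega$ with values in $\Lambda^\times$. Since $B\Omega^+\to B\Omega$ is a homotopy equivalence, they agree over $\Omega$. Hence the extension splits.

Now (Z2) gives $\Phi$. It matches the objects $\mathrm{Ch}\nabla_w$, because $\nabla_w$ is given on both sides by the same complex of tilting objects. ∎

## 7. Generation

Let $b\in G(L)$ and $\sigma_b=\mathrm{Ad}(b)\sigma$. Let $M$ be the Levi subgroup of the slope decomposition, so that $G_b(F)=M(L)^{\sigma_b}$. Let $N$ and $\bar N$ be the unipotent groups contracted by $\sigma_b$ and by $\sigma_b^{-1}$.

**Lemma 7.1.** *Suppose that $\sigma_b$ permutes the fields $E_i$ and the characters $\xi_i|_{1+\mathfrak p_{E_i}}$, and translates $x$ by the Newton vector of $b$. Let $Q=Q_x$, or let $Q=J_x$ with $x$ generic between distinct slopes. Then $Qb\sigma(Q)$ lies in the stratum $b$, and*
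$$Qb\sigma(Q)/\mathrm{Ad}_\sigma Q=B(Q\cap G_b(F)).$$

*Proof.* This is the argument of [GHKR, §6]. We have $Q=Q_NQ_MQ_{\bar N}$, with
$$\sigma_bQ_M=Q_M,\qquad\sigma_bQ_N\subset Q_N,\qquad\sigma_b^{-1}Q_{\bar N}\subset Q_{\bar N}.$$
The same holds for each $Q\cap G_{\ge t}$. Any element of $Qb\sigma(Q)$ is $Q$-conjugate to some $hb$ with $h\in Q$. We remove $h$ one graded piece at a time. On the $M$-part we use Lang's theorem. On the other two parts we use the topological nilpotence of $\sigma_b^{\pm1}$.

So $Qb\sigma(Q)$ is a single orbit. The $G_b(F)$-torsor over it, pulled back from the stratum, is the disjoint union of the translates $Q\gamma$ with $\gamma\in G_b(F)$. This gives the formula. ∎

We use Fintzen's exhaustion theorem [Fi, Theorem 7.12] in the following form. Since $p>n$, every irreducible representation of $G_b(F)$ contains Yu's character $\prod\hat\phi_i$ of a group
$$K_+=G^0_{x,0+}G^1_{x,r_0/2+}\cdots G^d_{x,r_{d-1}/2+}.$$
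Here $G^0\subset\dots\subset G^d=G_b$ are tame twisted Levi subgroups, and $x$ lies in the building of $G^0$. Each $\phi_i$ is a character of $G^i(F)$. For $i<d$ it is $G^{i+1}$-generic of depth $r_i$, and $0<r_0<\dots<r_{d-1}$.

To translate this into our terms, choose a maximal $F$-torus of $G^0$ that is maximally split over $L$ and has $x$ in its apartment. Over $L$ it is $\prod E_i^\times$, with $\bigoplus E_i=L^n$. By Lang's isogeny, $\prod\phi_i$ gives a $\sigma_b$-stable family of characters of the groups $1+\mathfrak p_{E_i}$.

The $\phi_i$ factor through reduced norms. So $r_{ab}=0$ for roots of $G^0$, and genericity says that $r_{ab}=r_i$ for roots of $G^{i+1}$ outside $G^i$. Distinct embeddings of one $E_i$ give roots outside $G^0$. We therefore obtain the wild part of a datum, with $K_+=Q_x\cap G_b(F)$. Yu's character is the one defined by $\Theta$, by the description after Lemma 3.2.

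**Theorem 7.2.** *We have $\mathrm{Shv}(\mathrm{Isoc}_G)=\prod_{\mathfrak t}\mathcal C_{\mathfrak t}$, over the equivalence classes of stable data.*

*Proof.* The $\mathcal C_{\mathfrak t}$ are mutually orthogonal and generated by compact objects. So it suffices to show that an object $\mathcal N$ right orthogonal to all of them is zero.

Pull $\mathcal N$ back to $LG$, and put $\mathcal I=\{X:X*\mathcal N=0\}$. By (2.1), $\mathcal I$ is a two-sided ideal. By the equivariance of $\mathcal N$, it is also stable under averaging by conjugation.

*Every $e_u$ lies in $\mathcal I$.* We have $e_u*\mathcal N=e_u*\mathcal N*\sigma e_u$. For a datum that is not stable, this vanishes by Lemma 5.2(iii). For the chosen point of a stable datum, it is a shift of $\mathrm{Ch}^R\mathcal N=0$. Lemma 5.1 and conjugation give all other cases.

*Every $e_u^+=e_{K_u^+,\Theta}$ lies in $\mathcal I$.* The sheaf $e_u^+*\mathcal N$ is equivariant on both sides. By Proposition 4.1, it vanishes if its $!$-restrictions to the cosets $T\dot w$ vanish, for all monomials $\dot w$. Each restriction is equivariant for a Lang isogeny of $T$. It is therefore a sum of shifted characters of $T$. The previous step, applied with every tame character $\chi$, shows that no character occurs.

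*Every $e_{Q_x,\Theta}$ lies in $\mathcal I$.* By Lemma 3.1, we can choose $z$ near $(x,0)$, on the same tame walls and on no wild wall. Choose $u$ near $z$ on no wall. The average of $e_u^+$ under conjugation by $K_z$ is the Springer sheaf of $\bar G_z$, twisted by $\Theta$. It has a shift of $e_{K_z^+,\Theta}$ as a summand.

The subgroup $K_z^+/Q_x$ is Lagrangian in $J_x^+/Q_x$. So $J_x^+/K_z^+$ permutes the extensions of $\Theta|_{Q_x}$ to $K_z^+$ simply transitively. By Fourier inversion, the average of $e_{K_z^+,\Theta}$ under $J_x^+$ is a shift of $e_{Q_x,\Theta}$.

*Conclusion.* Suppose $\mathcal N\ne0$. By (Z1), some $i_b^!\mathcal N$ is nonzero. Its cohomology then contains one of Yu's characters. By Lemma 7.1, the restriction of $\mathcal N$ to $Q_xb\sigma(Q_x)$ has the corresponding rank one local system as a shifted summand. This is the local system defined by $\Theta$ and $\sigma\Theta$, which agree on $Q_x\cap\sigma_bQ_x$ by Lemma 3.2. It is left $(Q_x,\Theta)$-equivariant. So $e_{Q_x,\Theta}*\mathcal N\neq0$, a contradiction. ∎

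## 8. End of the proof of Theorem B

### Newton strata

Let $b\in B(H)$. It is represented by an element of length zero in the extended affine Weyl group of the centralizer of its Newton vector $\nu$. After conjugation, we obtain a representative $w\in\tilde W$ and a point $y$ of the base alcove with $w\sigma(y)=y+\nu$. We may take $y$ generic between distinct slopes.

By (2.1) and Lemma 5.1, we may compute $\mathrm{Ch}\nabla_w$ using a point $u$ near $(y,0)$. The relevant sheaf is then a $*$-extension from $J_y\dot w\sigma(J_y)$. By Lemma 7.1, $\mathrm{Ch}\nabla_w$ is a $*$-extension from the stratum $b'=[\dot w]$.

For $H$, the same argument gives a shift of $i_{b*}\operatorname{c-Ind}_{I_b}^{H_b(F)}\Lambda$, where $I_b$ is an Iwahori subgroup. This object generates the unipotent part of the stratum. This proves (a).

Both $b=1$ and $b'=1$ are equivalent to $\nu=0$. So $\Phi$ identifies the Iwahori block of $H(F)$ with $\mathcal C_{\mathfrak t}\cap\mathrm{Rep}(G(F))$.

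### The classical correspondence

Let $y$ be a $\sigma$-fixed point in the closure of the base alcove, and let $w\in W$ fix $y$. Take $u$ in the alcove near $(y,0)$. Put $J=J_y$, and
$$Y_w=\{gK\in J/K: g^{-1}\sigma(g)\in K\dot w\sigma(K)\}.$$
This variety is smooth of dimension $d(u,w\sigma u)$. The character $\lambda$ defines a rank one local system $\mathcal L_\chi$ on it. By Lang's theorem, $J/\mathrm{Ad}_\sigma J=BJ^\sigma$. So, up to a shift independent of $w$,
$$\mathrm{Ch}\nabla_w=\operatorname{c-Ind}_{J^\sigma}^{G(F)}R\Gamma(Y_w,\mathcal L_\chi)[\dim Y_w]. \tag{8.1}$$

In particular, $\mathrm{Ch}(e)$ is a sum of shifted projective representations. Its derived endomorphism algebra is the Iwahori–Hecke algebra of $H(F)$. That algebra lies in degree zero and has no nontrivial central idempotent, so only one shift occurs. Shift $\Phi$ to put it in degree zero. Then $\Phi$ is $t$-exact on the trivial stratum, and its image there is one Bernstein block. By Theorem 7.2, each Bernstein block arises from exactly one class of stable data.

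Suppose first that $\mathfrak t$ is a single $\sigma$-orbit of length $f$. The block is then the category of $\Lambda[t^{\pm1}]$-modules. Its centre has dimension one, so it is supercuspidal.

The element $t$ comes from $X=\nabla_\omega$, where $\omega$ generates $\Omega^\sigma$ and $v(\det\dot\omega)=f$. Twisting by $\zeta^{v(\det)}$ is tensoring with a local system on $\mathrm{Isoc}_G$ that is trivial on $LG/\mathrm{Ad}_\sigma U$. It fixes $\mathrm{Ch}(e)$ and multiplies $t$ by $\zeta^{\pm f}$. So a supercuspidal representation in the block has exactly $f$ unramified self-twists. Its parameter therefore restricts on inertia to one Frobenius orbit of length $f$.

For general $\mathfrak t$, let $\pi_j$ be a supercuspidal representation obtained in this way from the $j$-th orbit. The $\pi_j$ are pairwise inertially inequivalent. Take $y$ generic among the $\sigma$-fixed points of the alcove. Let $M_0$ be the Levi subgroup with one block for each $\sigma$-orbit in $I$.

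The groups $J$ and $K$ have Iwahori factorizations along $M_0$ with the same unipotent factors, and $\lambda$ is trivial on those factors. So the representation of $J^\sigma$ in (8.1), for $w=1$, is trivial on those factors. On $J^\sigma\cap M_0$ it is the tensor product of the representations for the single orbits. By Mackey's formula, it occurs in the parabolic induction of $\boxtimes_j\pi_j^{\boxtimes m_j}$.

The block thus has that cuspidal support. Its classical inertial type $\tau$ has invariants $(m_j,f_j)$, so $H=H_\tau$. Set $\mathcal C_\tau=\mathcal C_{\mathfrak t}$ and $\Phi_\tau=\Phi$. This proves (b).

### The Whittaker normalization

For a finitely generated projective representation $\Pi$ of $G(F)$, let $\mu(\Pi)$ be its von Neumann dimension. This is the trace, evaluated at the identity, of an idempotent matrix over the Hecke algebra defining $\Pi$. It is additive. For a compact open subgroup $C$, we have $\mu(\operatorname{c-Ind}_C^{G(F)}\rho)=\dim\rho/\mathrm{vol}(C)$.

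Say that $\Pi$ has *rank one* in a block if $\mathrm{Hom}(\Pi,\pi)$ is a line for irreducible $\pi$ in general position. We use two results.

- By [BK], a Bernstein block of $\mathrm{GL}_n(F)$ has a type whose Hecke algebra $\mathcal H$ is a tensor product of affine Hecke algebras of type $\mathrm{GL}$. The identification preserves supports.
- By [CS, §§2–3], the rank one projective $\mathcal H$-modules are the $\mathcal H\otimes_{\mathcal H_{\rm fin}}\eta$, for characters $\eta$ of the finite Hecke algebra. The component of $\mathcal W$ corresponds to $\eta=\mathrm{sgn}$. (The classification finds a generator over the lattice subalgebra that is an eigenvector of every $T_s$. It applies equally to tensor products.)

Write $q_w$ for the value of the trivial character on $T_w$. Up to a positive constant, $\mu(\mathcal H\otimes\eta)$ is the coefficient of $T_1$ in the idempotent of $\eta$. This coefficient is
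$$\Big(\sum_w\eta(T_w)^2q_w^{-1}\Big)^{-1}.$$
It is largest exactly for $\eta=\mathrm{sgn}$. So *the component of $\mathcal W$ is the unique rank one projective in the block with largest $\mu$.*

Let $W_0$ be the stabilizer of $y_0$ in $W$. It is the absolute Weyl group of $H$.

**Lemma 8.1.** *For $y=y_0$ and $w\in W_0$, the Euler characteristic of $R\Gamma(Y_w,\mathcal L_\chi)[\dim Y_w]$ is positive.*

*Proof.* Characters of $\mathbb G_m$ have at least $q-1\ge n$ Frobenius orbits of each length. So there is a $w\sigma$-invariant character $\chi'$ of $T$ with pairwise distinct coordinates. The local systems $\mathcal L_\chi$ and $\mathcal L_{\chi'}$ differ by one of order prime to $p$. By [DL, Theorem 3.2], they have the same Euler characteristic.

For $\chi'$ there are no relevant walls, so $\Delta=\nabla$. Thus $\mathcal L_{\chi'}$ extends cleanly to $J/K$. Proposition 4.2 then gives
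$$R\Gamma_c(Y_w,\mathcal L_{\chi'})=R\Gamma(Y_w,\mathcal L_{\chi'}).$$
This complex is nonzero, by (8.1) and Theorem 6.2.

The variety $Y_w$ is affine. Indeed, $J/K\to J/KJ^+$ is an affine map to a flag variety. The variety $Y_w$ is closed in the preimage of a Deligne–Lusztig variety, because orbits of unipotent groups on affine varieties are closed. That Deligne–Lusztig variety is affine, because $q>n$ [DL, Theorem 9.7].

By Artin vanishing, the cohomology of $\mathcal L_{\chi'}$ therefore lies in degree $\dim Y_w$. ∎

The rank one projectives in the Iwahori block of $H(F)$ are the $\Pi_\rho=\operatorname{c-Ind}_{H(\mathcal O_F)}^{H(F)}\rho$, where $\rho$ is trivial or Steinberg on each factor. The $\Phi(\Pi_\rho)$ are then all the rank one projectives in our block.

On each factor, the trivial character is the average of the Deligne–Lusztig characters $R_w(1)$, and the Steinberg character is the average of the $(-1)^{\ell(w)}R_w(1)$ [DL]. Apply (8.1) for $H$, and then apply $\Phi$. This gives
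$$\mu(\Phi\Pi_\rho)=\frac1{|W_0|}\sum_{w\in W_0}\kappa_\rho(w)\,\mu(\Phi\,\mathrm{Ch}\nabla_w),$$
where $\kappa_\rho:W_0\to\{\pm1\}$ is trivial exactly when $\rho=\mathrm{St}$.

By Lemma 8.1, the numbers $\mu(\Phi\,\mathrm{Ch}\nabla_w)$ are nonzero and all have the same sign. The case $w=1$ shows that they are positive. So the maximum occurs at $\rho=\mathrm{St}$, and $\Phi(\Pi_{\rm St})$ is the component of $\mathcal W$. This proves (c), and completes the proofs of Theorems B and A. ∎

## References

- [AFMO] J. Adler, J. Fintzen, M. Mishra, K. Ohara, *Structure of Hecke algebras arising from types*, and *Reduction to depth zero for tame p-adic groups via Hecke algebra isomorphisms*, 2024.
- [BCHN] D. Ben-Zvi, H. Chen, D. Helm, D. Nadler, *Coherent Springer theory and the categorical Deligne–Langlands correspondence*, Invent. Math. 235 (2024).
- [BK] C. Bushnell, P. Kutzko, *The admissible dual of GL(N) via compact open subgroups*, 1993; *Semisimple types in GL(n)*, Compositio Math. 119 (1999).
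- [BY] R. Bezrukavnikov, Z. Yun, *On Koszul duality for Kac–Moody groups*, Represent. Theory 17 (2013).
- [CS] K. Y. Chan, G. Savin, *Bernstein–Zelevinsky derivatives: a Hecke algebra approach*, IMRN (2019), arXiv:1702.01259.
- [DF] J.-F. Dat, J. Fintzen, *Parametrization and reduction to depth zero of $\overline{\mathbb Z}[1/p]$-blocks of tame p-adic groups*, arXiv:2602.12333.
- [DL] P. Deligne, G. Lusztig, *Representations of reductive groups over finite fields*, Ann. of Math. 103 (1976).
- [DLYZ] G. Dhillon, Y. W. Li, Z. Yun, X. Zhu, *Endoscopy for metaplectic affine Hecke categories*, arXiv:2507.16667.
- [EW] B. Elias, G. Williamson, *Soergel calculus*, Represent. Theory 20 (2016); *Localized calculus for the Hecke category*, Ann. Math. Blaise Pascal 30 (2023).
- [Fi] J. Fintzen, *Types for tame p-adic groups*, Ann. of Math. 193 (2021).
- [FS] L. Fargues, P. Scholze, *Geometrization of the local Langlands correspondence*, arXiv:2102.13459.
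- [Fu] R. Fu, *Two categorifications of the local Langlands correspondence for tori*, arXiv, November 2025.
- [GHILZ] I. Gleason, L. Hamann, A. Ivanov, J. Lourenço, K. Zou, *On the schematic and analytic constructions of the local Langlands category*, arXiv:2606.02799.
- [GHKR] U. Görtz, T. Haines, R. Kottwitz, D. Reuman, *Affine Deligne–Lusztig varieties in affine flag varieties*, Compositio Math. 146 (2010).
- [HM] D. Hansen, L. Mann, *The categorical local Langlands conjecture*, arXiv:2606.00983.
- [HSX] D. Helm, M. Solleveld, Y. Xu, *A generic categorical local Langlands correspondence for quasi-split reductive groups*, arXiv:2606.10149.
- [Ro] A. Roche, *Types and Hecke algebras for principal series representations of split reductive p-adic groups*, Ann. Sci. ÉNS 31 (1998).
- [RW] S. Riche, G. Williamson, *Tilting modules and the p-canonical basis*, Astérisque 397 (2018).
- [YZ] Z. Yun, X. Zhu, *Affine Hecke categories in equal and mixed characteristic*, arXiv:2511.10071.
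- [Z1] X. Zhu, *Coherent sheaves on the stack of Langlands parameters*, arXiv:2008.02998.
- [Z2] X. Zhu, *Tame categorical local Langlands correspondence*, arXiv:2504.07482.
- [Zo] K. Zou, *The categorical form of Fargues' conjecture for tori*, arXiv:2202.13238.
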